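# The David–Semmes problem for the kernel $\bar z/z^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jaye and Nazarov constructed a purely unrectifiable measure for which the singular integral with kernel $\bar z/z^2$ is bounded in $L^2$. They asked for an Ahlfors–David regular example. We prove that none exists: for regular measures, boundedness is equivalent to uniform rectifiability. More generally, boundedness and positive lower density imply rectifiability. The proof symmetrizes the kernel against the Cauchy kernel.

## 1. Introduction

Discs $B(z,r)$ are closed. A measure $\mu$ on $\mathbb C$ with support $E$ is *regular* with constant $A$ if $\operatorname{diam}E>0$ and
$$A^{-1}r\le\mu(B(\xi,r))\le Ar\qquad(\xi\in E,\ 0<r\le\operatorname{diam}E).$$
It is *uniformly rectifiable* if in addition $E$ lies in a regular curve. The David–Semmes problem for a given kernel asks whether $L^2(\mu)$-boundedness of its singular integral forces a regular $\mu$ to be uniformly rectifiable.

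**Previous results.** The answer is yes for the Cauchy kernel [MMV]. Mateu, Prat and Verdera [MPV] showed by symmetrization that one real component of that kernel controls the whole Cauchy transform, and that $n-1$ components of $x/|x|^2$ suffice in $\mathbb R^n$. The same method gives a positive answer for $(\operatorname{Re}z)^{2n-1}/|z|^{2n}$ [CMPT]. It also does so for $(\operatorname{Re}z)^3/|z|^4+t\operatorname{Re}z/|z|^2$ when $t<-\sqrt2$ or $t>-t_0$, with $t_0>0$ small [Ch, CMT1, CMT2]. For $t=-1$ there is a purely unrectifiable example due to Huovinen [H2]. For Riesz kernels, codimension one is settled in [NTV1], and the recent preprint [O] treats the remaining codimensions.

The standard example of a kernel to which the curvature method does not apply is Huovinen's kernel $z^3/|z|^4$, or its conjugate $\bar z/z^2$. For this kernel, existence of *principal values* implies rectifiability. Huovinen [H1] proved this assuming positive lower density, and Jaye and Merchán [JM] assuming only positive finite upper density.

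Boundedness in $L^2$ does not imply rectifiability: Jaye and Nazarov [JN1] gave a counterexample, which was extended in [MP]. Their measure has zero lower density, and they posed the problem of constructing a regular one.

**New results.** Let $\ell(z)=\alpha z+\beta\bar z$ with $|\alpha|\ne|\beta|$, and put
$$K(z)=\frac{\ell(z)}{z^2},\qquad T_\varepsilon\mu(z)=\int_{|z-\xi|>\varepsilon}K(z-\xi)\,d\mu(\xi).$$
Define $\mathcal C_\varepsilon\mu$ in the same way with the kernel $1/z$. We say that $T$ is *bounded on $L^2(\mu)$* if the operators $f\mapsto T_\varepsilon(f\mu)$ are uniformly bounded. The case of [JN1] is $\ell(z)=\bar z$.

**Theorem 1.** *If $\mu$ is compactly supported and regular with constant $A$, then for every $\varepsilon>0$,*
$$\int|\mathcal C_\varepsilon\mu|^2d\mu\le C(A,\ell)\Big(\int|T_\varepsilon\mu|^2d\mu+\mu(\mathbb C)\Big).$$

**Corollary 2.** *A regular measure $\mu$ is uniformly rectifiable if and only if $T$ is bounded on $L^2(\mu)$.*

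**Corollary 3.** *Let $\mu$ be finite, with linear growth $\mu(B(z,r))\le Ar$. Suppose that $\liminf_{r\to0}\mu(B(\xi,r))/r>0$ for $\mu$-a.e. $\xi$, and that $T$ is bounded on $L^2(\mu)$. Then $\mu$ is rectifiable.*

By [JN1], the lower density hypothesis cannot be dropped. We make no claim about $z^k/|z|^{k+1}$ for $k\ge5$.

**Method.** As in [MPV], we use symmetrization to show that another kernel controls the Cauchy transform. The symmetrization of $\bar z/z^2$ against its conjugate is negative on equilateral triangles, so we symmetrize against $1/z$ instead. If $a=z_1-z_2$, $b=z_2-z_3$ and $c=z_3-z_1$, then
$$\sum_{\sigma\in S_3}\frac{K(z_{\sigma1}-z_{\sigma2})}{z_{\sigma1}-z_{\sigma3}}=\frac{\ell(a)+\ell(b)+\ell(c)}{abc}=0.$$
The same cancellation holds with any number of Cauchy factors. To see this, differentiate $\sum_i\prod_{j\ne i}(z_i-z_j)^{-1}=0$ along $z\mapsto z+t\ell(z)$.

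Localized, these identities become infinitely many conservation laws (§2). They reduce Theorem 1 to a rigidity theorem (§3), which we prove in §§4–7. The reduction is in the spirit of the reflectionless measures of [JN2] and the split states of De Lellis and Otto [DO].

The case $\beta=0$ of Theorem 1 is trivial, so we assume $\beta\ne0$ in §§2–7. We write $y=\operatorname{Im}z$. Implicit constants may depend on $A$, $\ell$ and indices $j$.

## 2. Conservation laws

### 2.1. Quoted results

Let $c^2(\nu)$ be the integral against $\nu^3$ of the inverse squared circumradius. Let $c_\varepsilon^2(\nu)$ be the same integral over triples with mutual distances greater than $\varepsilon$. The book [T] is a general reference for the following facts.

- **(R1)** For finite $\nu$ with linear growth, $\int|\mathcal C_\varepsilon\nu|^2d\nu=\frac16c_\varepsilon^2(\nu)+O(\nu(\mathbb C))$ [MV].
- **(R2)** If $\nu$ has linear growth and is supported on a continuum $\Sigma$, then $c^2(\nu)\lesssim\mathcal H^1(\Sigma)$ (Jones; see [T, Chapter 3]).
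- **(R3)** A regular $\mu$ is uniformly rectifiable if $c^2(\mu|_{B(z,r)})\le Cr$ for all discs [MMV]. In that case $T$ is bounded on $L^2(\mu)$ [D1].
- **(R4)** Let $Z$ be compact with finite length. If $c^2(\mathcal H^1|_Z)<\infty$, then $Z$ is rectifiable [L]. If $Z$ is purely unrectifiable, it is removable for bounded holomorphic functions [D2].
- **(R5)** For finite $\nu$, $\lim_{\varepsilon\to0}\mathcal C_\varepsilon\nu$ exists $\mathcal H^1$-a.e. on every rectifiable set. On every line, $\mathcal H^1\{\sup_\varepsilon|\mathcal C_\varepsilon\nu|>t\}\le C\nu(\mathbb C)/t$ [MM].
- **(R6)** If $\nu$ has linear growth and $T$ is bounded on $L^2(\nu)$, then so is $f\mapsto T_*(f\nu)=\sup_\varepsilon|T_\varepsilon(f\nu)|$ [T, Chapter 2].

### 2.2. Potentials

Let $\mu$ be regular with support $E$, so that $\mu\approx\mathcal H^1|_E$. Put
$$X=\mathbb C\setminus E,\qquad \rho(z)=\operatorname{dist}(z,E),\qquad \mathcal C=\mu*\tfrac1z,\qquad T=\mu*K.$$
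If $E$ is unbounded, the potentials are defined through their differences, up to additive constants.

The usual kernel estimates show that both potentials have norm $O(1)$ in $BMO(\mathbb C)$ and gradient $O(1/\rho)$ on $X$. For finite $\mu$, their means over $B(z,r)$ are $\mathcal C_r\mu(z)+O(1)$ and $T_r\mu(z)+O(1)$.

Consider rescalings $r_n^{-1}\mu(z_n+r_n\,\cdot)$ with $\rho(z_n)\lesssim r_n\lesssim\operatorname{diam}E$. They have subsequences converging weakly to a regular measure, and the supports converge locally in the Hausdorff sense. After constants are subtracted, the potentials converge locally uniformly off the limit support. By the John–Nirenberg inequality they also converge in every $L^p_{\rm loc}$, $p<\infty$. All this remains true if $\mu$ varies with $n$ and $A$ is fixed.

Since $K\,dz-z^{-1}d\ell=-d(\ell/z)$, we have, in distributions on $\mathbb C$,
$$d(\mathcal C\,dz)=2\pi i\mu,\qquad d(T\,dz-\mathcal C\,d\ell)=0.$$
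A closed form with coefficients in $L^p_{\rm loc}$, $p>2$, has a continuous primitive. Choose a continuous $V$ with $dV=T\,dz-\mathcal C\,d\ell$, and set
$$D=\ell\,\mathcal C+V.\tag{1}$$
On $X$ we have $dD=(T+\ell\,\mathcal C')\,dz$, so $D$ is holomorphic there.

Define two formal power series in $\lambda$, with distributions as coefficients:
$$a=\sum a_j\lambda^j=d\big(e^{\lambda\mathcal C}dz\big),\qquad b=\sum b_j\lambda^j=d\Big(e^{\lambda\mathcal C}T\,dz-\frac{e^{\lambda\mathcal C}-1}{\lambda}\,d\ell\Big).$$
On $X$, the form defining $b$ equals $e^{\lambda\mathcal C}dD-d\big(\ell(e^{\lambda\mathcal C}-1)/\lambda\big)$, which is closed. Hence **all $a_j$ and $b_j$ are supported on $E$.** This is the localized symmetrization: for $j+1$ point masses, the multilinear part of the residue theorem for $\mathcal C^jdD$ is the identity of §1.

We have $a_0=b_0=0$ and $a_1=2\pi i\mu$. Adding a constant $c$ to $\mathcal C$ multiplies $a$ and $b$ by $e^{\lambda c}$. Adding $c$ to $T$ adds $ca$ to $b$.

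### 2.3. States

A *state* is a regular measure with unbounded support such that $b=\Gamma a$ for some $\Gamma\in\mathbb C[[\lambda]]$. We fix the additive constant in $T$ by requiring $\Gamma(0)=0$. A *flat* measure is a positive multiple of length on a line.

**Theorem 4.** *Every state is flat.*

A *limit* of a state is a limit of its rescalings as above. A *tangent* at $\xi$ is a limit with $z_n=\xi$ and $r_n\to0$. Limits of limits are limits.

Let $c_n$ be the mean of the rescaled $T$ over the unit disc. If we subtract $c_n$ from that potential, $b_1$ becomes $-c_na_1$. Both $b_1$ and $a_1$ converge along subsequences, the latter to a nonzero limit, so $c_n$ is bounded. It follows that:

- for a state, $T$ is bounded on $X$;
- every limit of a state is a state with the same $\Gamma$, and the normalized potentials $T$ converge.

The winding number of a compact cycle $\gamma\subset X$ is locally constant near $E$. Testing $b=\Gamma a$ on a mollification of it gives
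$$\oint_\gamma e^{\lambda\mathcal C}dD=\Gamma(\lambda)\oint_\gamma e^{\lambda\mathcal C}dz.\tag{2}$$

For a flat measure of density $m$ and unit direction $e$, we have $\mathcal C=\mp i\pi m\bar e$ on the two sides, and $T=(\ell(e)/e)\mathcal C$. Computing the jumps gives
$$\Gamma(\lambda)=\frac{\ell(e)}e\Big(\pi m\bar e\cot(\pi m\bar e\lambda)-\frac1\lambda\Big).$$
Since $\ell(e)\neq0$, the poles of $\Gamma$ determine $m$ and $\pm e$. So all flat limits of a given state have the same direction and density.

If a state has a flat limit, we can *normalize* it by rotating and by multiplying $\mu$ and $\ell$ by constants. The flat limits are then horizontal with density one, $\ell(z)=z+\kappa y$ with $\kappa\ne0$, and $\Gamma=\pi\cot\pi\lambda-1/\lambda$. Multiply $b=\Gamma a$ by $2i\lambda\sin\pi\lambda$ and compare coefficients. We find that, for every polynomial $\Psi$, the form
$$\omega_\Psi=\big[(T-i\pi)\Psi'(\mathcal C+i\pi)-(T+i\pi)\Psi'(\mathcal C-i\pi)\big]dz-\kappa\big[\Psi(\mathcal C+i\pi)-\Psi(\mathcal C-i\pi)\big]dy\tag{3}$$
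is closed on all of $\mathbb C$.

## 3. Theorem 4 implies Theorem 1

We may assume that $\operatorname{diam}E=1$ and $\varepsilon=2^{-k}\le1$. The potentials are taken to vanish at infinity. Let $P_t$ be the Poisson kernel of $\mathbb C\times(0,\infty)$, and let $u(z,t)=P_t*\mu(z)$. Define formal series $\Lambda=\sum_{j\ge1}\Lambda_j\lambda^j$ and $H=\sum_{j\ge0}H_j\lambda^j$ by
$$P_t*a=2\pi i\lambda\,u\,e^{\Lambda},\qquad P_t*b=H\cdot(P_t*a).$$

**Lemma 5.** *For $0<t\le1$, the functions $\Lambda_j$ $(j\ge2)$, $H_j$ $(j\ge1)$, and all $t\nabla\Lambda_j$ and $t\nabla H_j$ are $O(1)$. For $\xi\in E$,*
$$|\Lambda_1(z,t)-\mathcal C_t\mu(\xi)|+|H_0(z,t)-T_t\mu(\xi)|\lesssim\log(2+|z-\xi|/t).$$

*Proof.* Let $\xi_0\in E$ be nearest to $z$, and put $R=t+\rho(z)$ and $r=\min(R,1)$. Then $u\approx tr/R^3$. Subtract from $\mathcal C$ and $T$ their means over $B(\xi_0,r)$. This subtracts the same constants from $\Lambda_1$ and $H_0$, and changes no other coefficient.

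Cutting off $P_t(z-\cdot)$ away from $E$, we obtain a test function $\varphi$ that agrees with it near $E$ and satisfies
$$|\nabla\varphi(\zeta)|\lesssim\frac t{rR^3}\Big(1+\frac{|\zeta-\xi_0|}r\Big)^{-4}.$$
Since $a_j$ and $b_j$ are supported on $E$, the John–Nirenberg inequality gives
$$|P_t*a_j|+|P_t*b_j|\lesssim\int|\nabla\varphi|\,(1+|\mathcal C|+|T|)^{j+1}\lesssim u.$$
The same bound holds on the ball of radius $t/2$ about $(z,t)$, so harmonicity gives the gradient bounds. The last assertion follows by comparing means of $BMO$ functions. ∎

**Energy estimates.** Put
$$M=1+\int|T_\varepsilon\mu|^2d\mu,\qquad N=M+\int|\mathcal C_\varepsilon\mu|^2d\mu,\qquad \|f\|_*^2=\int_\varepsilon^1\!\!\int_{\mathbb C}|\nabla f|^2u\,(t-\varepsilon).$$
Let $\mathcal Lf=u^{-1}\Delta(uf)=\Delta f+2\nabla\log u\cdot\nabla f$. Since $ue^\Lambda$ and $uHe^\Lambda$ are harmonic,
$$\mathcal L\Lambda_j=-\sum_{i=1}^{j-1}\nabla\Lambda_i\cdot\nabla\Lambda_{j-i},\qquad\mathcal LH_j=-2\sum_{i=0}^{j-1}\nabla\Lambda_{j-i}\cdot\nabla H_i.\tag{4}$$
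Let $f$ be any of these coefficients. Integrate $\mathcal L|f|^2=2|\nabla f|^2+2\operatorname{Re}(\bar f\mathcal Lf)$ against $(t-\varepsilon)u$. The boundary terms at $t=1$ are $O(1)$, so
$$\|f\|_*^2\lesssim1+\int_{\mathbb C}(|f|^2u)(\cdot,\varepsilon)+\int_\varepsilon^1\!\!\int_{\mathbb C}|f|\,|\mathcal Lf|\,u\,(t-\varepsilon).$$
Since $\mathcal L\Lambda_1=\mathcal LH_0=0$, Lemma 5 gives $\|\Lambda_1\|_*^2\lesssim N$ and $\|H_0\|_*^2\lesssim M$.

The other coefficients are bounded. By (4), Cauchy–Schwarz and induction, $\|\Lambda_j\|_*^2\lesssim N$ for all $j$. In the same way, $\|H_j\|_*^2\lesssim1+N^{1/2}\sum_{i<j}\|H_i\|_*$ for $j\ge1$. Hence
$$\|H_j\|_*^2\lesssim N(M/N)^{2^{-j}}.\tag{5}$$

**Counting bad scales.** Call $(\xi,r)$, with $\xi\in E$, *good* if there is a line $L$ such that every point of $(E\cup L)\cap B(\xi,10r)$ is within $r/100$ of both $E$ and $L$. Otherwise call it *bad*.

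There are $J$ and $\eta\in(0,1/3)$, depending only on $A$ and $\ell$, such that every bad pair with $r<\eta$ satisfies
$$\sum_{j\le J}\int_{B(\xi,r)\times(2r,3r)}|\nabla H_j|^2\ge\eta r.\tag{6}$$
Suppose not, and rescale counterexamples with $J\to\infty$ and $\eta\to0$. The Poisson extensions converge, by the $L^p_{\rm loc}$ convergence and the $BMO$ bounds. For the limit measure, every $H_j$ is constant on an open set. By harmonicity, $P_t*b=\Gamma\,P_t*a$ everywhere for a constant series $\Gamma$. Letting $t\to0$ shows that the limit is a state. It is flat by Theorem 4, which contradicts badness.

Let $\mathcal N_n$ be a maximal $2^{-n}$-separated subset of $E$, and put
$$S=\sum_{0\le n<k}2^{-n}\,\#\{\xi\in\mathcal N_n:(\xi,2^{-n})\text{ is bad}\}.$$
The corresponding regions in (6) have bounded overlap, and $u(t-\varepsilon)\approx1$ on them. So (5) gives
$$S\lesssim N(M/N)^{2^{-J}}.\tag{7}$$

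**Closing the estimate.** An *$r$-component* of $E$ is an equivalence class under finite chains in $E$ with steps at most $r$. Two points of $E$ at distance at most $2^{-n}$ lie in a disc $B(\xi,2^{1-n})$ with $\xi\in\mathcal N_n$. This disc meets only one $2^{-n-1}$-component if $(\xi,2^{-n})$ is good, and $O(1)$ of them otherwise.

For each bad pair with $n<k$, join $\xi$ by segments inside the disc to each of these components. By induction on $n$, any two points of $E$ are connected by a chain of such segments and steps of length at most $\varepsilon$.

Next join the endpoints of the segments to nearest points of $\mathcal N_k$, and join all points of $\mathcal N_k$ at distance at most $3\varepsilon$. Finally attach a segment $I_\xi$ of length $\varepsilon$ at each $\xi\in\mathcal N_k$. The result is a continuum of length $\lesssim1+S$.

Spread the $\mu$-mass of the Voronoi cell of each $\xi\in\mathcal N_k$ uniformly on $I_\xi$. The resulting measure $\nu$ has linear growth, and $\mathcal C_\varepsilon\nu(z')=\mathcal C_\varepsilon\mu(z)+O(1)$ when $|z-z'|\lesssim\varepsilon$. By (R1), (R2) and (7),
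$$N\lesssim M+S\lesssim N(M/N)^{2^{-J}}.$$
Since $N$ is finite, $N\lesssim M$. This is Theorem 1. ∎

## 4. States with a rectifiable part

**Proposition 6.** *A state that is not purely unrectifiable is flat.*

*Proof.* Let $Z\subset E$ be rectifiable with positive length. At a.e. $\xi\in Z$ the measure has a unique tangent, which is flat. Normalize the state.

At such a point, sufficiently short nontangential cones above and below $\xi$ lie in $X$. The mean of $\mathcal C$ over $B(\xi,r)$ differs from the truncated Cauchy integral by $r^{-2}\int_{B(\xi,r)}\overline{(\xi-\zeta)}\,d\mu(\zeta)$, which tends to zero. By (R5), these means converge a.e. to some $p(\xi)$. Convergence to the tangent therefore gives the nontangential limits
$$\mathcal C\to p(\xi)\mp i\pi,\qquad T\to\mp i\pi,\qquad\rho\,\mathcal C'\to0,\tag{8}$$
with the upper sign from above.

Up to a null set, $Z$ is a countable union of compact sets $Z'$ of positive length with the following property. There are $p_0\in\mathbb C$ and $r_0>10\operatorname{diam}Z'$ such that, for every $\xi\in Z'$, the double cone
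$$\{z:|z-\xi|<r_0,\ 2|\operatorname{Im}(z-\xi)|>|\operatorname{Re}(z-\xi)|\}$$
lies in $X$, and $|\mathcal C-(p_0\mp i\pi)|<1$ on its upper and lower halves respectively.

Given distinct $\xi_1,\xi_2\in Z'$, take a rectangle whose vertical sides pass through these points and whose boundary otherwise lies in their cones. The form (3) has a continuous primitive, so its integral around the rectangle is zero.

By Runge's theorem, there are polynomials $\Psi$ tending to $1$ on $B(p_0+2\pi i,2)$ and to $0$ on $B(p_0,2)\cup B(p_0-2\pi i,2)$. In the limit, only the integral of $-\kappa\,dy$ over the lower part of the rectangle remains. Hence $y(\xi_1)=y(\xi_2)$, and $Z'$ lies on a line $\{y=s\}$.

The function
$$g_s=T+\kappa(y-s)\mathcal C'=D'-(z+\kappa s)\mathcal C'$$
is holomorphic on $X$. By (8) and the Luzin–Privalov uniqueness theorem, it equals $-i\pi$ on the component of $X$ containing the upper cones. It equals $i\pi$ on the component containing the lower cones. So these two components are different.

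Every continuum in $E$ has finite length, so it is connected by rectifiable arcs. These arcs have horizontal tangents a.e., so the continuum is horizontal. Only countably many horizontal lines can contain a nondegenerate segment of $E$. Every point of a nondegenerate component of $E$ lies in a nondegenerate continuum in $E$. Therefore $y$ takes countably many values on each component of $E$, and so is constant on it.

A closed set that separates two points of the plane has a component that separates them. Thus points in different components of $X$ are separated by a full horizontal line contained in $E$. There are finitely many such lines, by the upper growth bound. In particular $\{y=s\}\subset E$, and $E$ is purely unrectifiable outside the union of these lines.

Let $\Omega$ be one of the open strips or half-planes complementary to the lines, and let $\{y=s\}$ bound it. The set $\Omega\setminus E$ is connected, and $g_s$ is constant on it by the argument above. Since $T$ is bounded, $\mathcal C'$ is bounded near each point of $E\cap\Omega$. By (R4), $\mathcal C'$ extends holomorphically to $\Omega$, and hence so does $\mathcal C$. Thus $\mu(\Omega)=0$.

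So $\mu$ is length on a finite union of horizontal lines, and $T$ is constant on each $\Omega$. By (8), $T=-i\pi$ just above each line and $T=i\pi$ just below it. Hence there is only one line. ∎

## 5. Purely unrectifiable states

In this section $\mu$ is a purely unrectifiable state. Then $E$ is totally disconnected and $X$ is connected. Since $\mu\ne0$, $\mathcal C$ is not constant. An *enclosure* is a bounded open set that meets $E$ and has polygonal boundary contained in $X$. Every point of $E$ lies in an enclosure.

Fix $\theta\in\mathbb R$ and put $h=\operatorname{Re}(e^{i\theta}\mathcal C)$ on $X$.

**Lemma 7.** *(a) If $Z$ is a nondegenerate continuum, then $\mathcal C$ is not constant on $Z\cap X$. (b) The function $h$ is unbounded above in every enclosure.*

*Proof.* (a) The set $Z\cap X$ is nonempty and has no isolated points.

(b) If $h$ were bounded above in an enclosure $G$, then $\exp(e^{i\theta}\mathcal C)$ would extend holomorphically to $G$ by (R4). So $\mathcal C$ would extend off a discrete set, giving $\mu(G)=0$. ∎

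Let $\mathsf B_t$ be Brownian motion, and let $\tau$ be its hitting time of $E$. Regularity implies that $E\cap B(\xi,r)$ has logarithmic capacity $\gtrsim r$ for $\xi\in E$. This gives the standard estimate
$$\mathbb P_z\big(\mathsf B\text{ leaves }B(z,r)\text{ before }\tau\big)\le C(\rho(z)/r)^c\tag{9}$$
for some $c>0$.

**Lemma 8.** *For every starting point in $X$, almost surely $\mathcal C(\mathsf B_t)$ has no finite limit as $t\uparrow\tau$. By conformal invariance, it is therefore a time change of a Brownian motion run for infinite time.*

*Proof.* Suppose the limit exists along a path ending at $\xi\in E$. Consider a tangent at $\xi$, taken along radii $r_n$. Subarcs of the path crossing $\{r_n/2\le|z-\xi|\le r_n\}$ converge, after rescaling and passing to a subsequence, to a nondegenerate continuum. The limiting Cauchy potential is constant on the part of this continuum outside the limit support. By Lemma 7(a) and Proposition 6, the tangent is flat.

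It remains to show that $\mathsf B_\tau$ a.s. avoids the set of points all of whose tangents are flat. If this set is nonempty, normalize the state and fix a small $\delta>0$. The set is covered by countably many compact sets $Z\subset E$ with the following property. For some $r_0>100\operatorname{diam}Z$, all $\xi\in Z$ and all $r\le r_0$, the set $E$ and the horizontal line through $\xi$ are within $\delta r$ of each other in $B(\xi,r)$.

Such a set $Z$ lies in a $2\delta$-Lipschitz graph $\Sigma$, so $\mathcal H^1(Z)=0$. The function $\psi(z)=\mathbb P_z(\mathsf B_\tau\in Z)$ is continuous and less than $1$ off $Z$.

If $z\in\Sigma\setminus Z$ and $\operatorname{dist}(z,Z)\le r_0/2$, then $\rho(z)\lesssim\delta\operatorname{dist}(z,Z)$, so $\psi(z)\le1/2$ by (9). On $\{\operatorname{dist}(\cdot,Z)\ge r_0/2\}$ we have $\sup\psi<1$, by the Markov property and compactness. Hence $\sup_{\Sigma\setminus Z}\psi<1$.

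By the F. and M. Riesz theorem, Brownian motion started in $X$ first meets $\Sigma$ outside $Z$ almost surely. So $\sup_X\psi<1$. But $\psi(\mathsf B_t)\to1$ a.s. on the event $\{\mathsf B_\tau\in Z\}$. This event therefore has probability zero. ∎

Call a path $p:[0,1]\to\mathbb C$ *liftable* if it avoids the critical values of $\mathcal C$ and, for every $t$, each point of $\mathcal C^{-1}(p(t))$ is the value at $t$ of a lift $[0,1]\to X$ of $p$.

**Lemma 9.** *Liftable paths are residual in the uniform topology.*

*Proof.* Let $O$ be an open disc containing $\mathcal C(z)$. By Lemma 8, there is a path from $z$, avoiding critical points, whose image stays in $O$ and ends in any prescribed nonempty open subset of $O$.

Fix a rational $t$, a rational open disc $\Delta$, and a branch of $\mathcal C^{-1}$ on $\Delta$. Apply the preceding observation along chains of small discs, forwards and backwards from time $t$. It shows that the paths along which this branch continues over $[0,1]$ are dense in $\{p:p(t)\in\Delta\}$. They also form an open set. There are countably many such conditions, and countably many critical values to avoid. ∎

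For a bounded component $U$ of $\{h>t_0\}$, a *peak* of $U$ is a point $\xi\in E$ with $\limsup_{U\ni z\to\xi}h(z)=\infty$.

**Lemma 10.** *The peaks of $U$ do not all lie on one line.*

*Proof.* Let $v=(h-t_0)1_U$. By Lemma 8, Brownian motion leaves $U$ strictly before $\tau$. Optional stopping and (9) give
$$v(z)\le C(\rho(z)/r)^c\sup_{B(z,r)}v.\tag{10}$$
Letting $r\to\infty$ shows that $v$ is unbounded. Also by (10), $v$ is continuous, and hence subharmonic, off the closed set of peaks.

Suppose all peaks lie on a line $L$. We claim that
$$\operatorname{dist}(z,L)/\rho(z)\to1\quad\text{as }h(z)\to\infty,\ z\in U.\tag{11}$$
Take $z_n\in U$ with $h(z_n)\to\infty$, and rescale about $z_n$ by $\rho(z_n)$. Along a subsequence we obtain a limit state with support $E_\infty$. The rescaled lines converge to a set $L_\infty$, which is a line or is empty.

The rescaled functions $v/v(z_n)$ are at most $1+|h-h(z_n)|/v(z_n)$, so they are bounded in $L^1_{\rm loc}$. By subharmonicity they are locally uniformly bounded off $L_\infty$. They converge to $1$ on the component $\Omega$ of $\mathbb C\setminus E_\infty$ that contains $0$.

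Now (10) forces $\partial\Omega\subset L_\infty$. So either $E_\infty\subset L_\infty$ or $\Omega$ is a half-plane. In both cases Proposition 6 gives $E_\infty=L_\infty$, which proves (11).

Choose $z_0\in U$ with $h(z_0)$ very large. Let $r=\operatorname{dist}(z_0,L)$, and let $n$ be the unit normal to $L$ pointing towards $z_0$. By (R5), there is a set of positive length of points $\xi\in L$, within $r/10$ of $z_0-rn$, at which
$$\sup_\varepsilon|\mathcal C_\varepsilon(\mu|_{B(z_0,10r)})(\xi)|\lesssim1.$$
For such $\xi$ and $0<t\le r$, the kernel estimates give $|h(\xi+tn)-h(z_0)|\lesssim1$ whenever $\rho(\xi+tn)\ge t/2$.

Decrease $t$ continuously from $r$. By this bound and (11), the point $\xi+tn$ remains in $U$ and satisfies $t/2<\rho(\xi+tn)<2t$ for all $t\in(0,r]$. Thus $\xi\in E$. So $\mathcal H^1(E\cap L)>0$, a contradiction. ∎

A *cut* consists of an enclosure $G$, a level $t_0>\max_{\partial G}h$, and a line $L$ such that:

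- $L$ misses $E\cap\overline G$;
- some component $U\subset G$ of $\{h>t_0\}$ has peaks on both sides of $L$.

Given a cut, let $G^+$ be the part of $G$ on one side of $L$. Put $\phi=1_{G^+}$ and $\gamma=\partial G^+$. Fix $t_1>\max_{L\cap\overline G}h$, and call a point of $G\cap X$ *high* if $h>t_1$ there. The high points stay a fixed positive distance from $L$.

## 6. Every state has a flat limit

**Proposition 11.** *Every state has a flat limit.*

*Proof.* Suppose not. By Proposition 6, the state and all its limits are purely unrectifiable. Compactness gives two uniform facts.

**(i)** Every $r$-component of $E$ has diameter $O(r)$. Otherwise some limit support would contain a nondegenerate continuum.

**(ii)** The image under $\mathcal C$ of any path in $B(z,\rho(z)/2)$ from $z\in X$ to the boundary has diameter at least some $c_0>0$. Otherwise Lemma 7(a) would fail in a limit. Consequently, the points reachable from a compact subset of $X$ by paths whose images have length at most a given number form a relatively compact subset of $X$.

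Choose $\theta$ so that distinct critical values of $w=e^{i\theta}\mathcal C$ have distinct real parts and distinct imaginary parts. Put $h=\operatorname{Re}w$.

**Step 1: there is a cut in every direction.** Take an enclosure $G_0$ and a level $t_0>\max_{\partial G_0}h$. By Lemma 7(b), there is a component $U\subset G_0$ of $\{h>t_0\}$. Let $Z_0$ be the component containing $U$ of the compact set
$$Z=(E\cup\{h\ge t_0\})\cap\overline{G_0}.$$
We claim that $\mu(Z_0)=0$.

Let $Q$ be a $2^{-n}$-component. By (i), a union of small grid squares around $Q$ has a boundary $\gamma_Q$ that encloses $Q$ and no other part of $E$, has length $O(2^{-n})$, and stays at distance $\approx2^{-n}$ from $E$. Put
$$c_Q=\frac1{4\pi i\mu(Q)}\oint_{\gamma_Q}\mathcal C^2dz.$$
The oscillation of $\mathcal C$ on $\gamma_Q$ is $O(1)$, and $\oint_{\gamma_Q}\mathcal C\,dz=2\pi i\mu(Q)$. Hence $\mathcal C=c_Q+O(1)$ on $\gamma_Q$. By Cauchy's theorem, the numbers $c_Q$ form a $\mu$-martingale, and its increments are bounded.

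If $\xi\in Z_0\cap E$, then $Z_0$ meets $\gamma_Q$ for all small $Q\ni\xi$. So $\operatorname{Re}(e^{i\theta}c_Q)$ is bounded below along these $Q$. A martingale with bounded increments converges a.e. on the set where it is bounded below. If $\mu(Z_0)>0$, this real martingale is therefore uniformly bounded on a set of positive measure. A tangent at a density point of that set has bounded $h$, contrary to Lemma 7(b). This proves the claim.

Every projection of $Z_0\cap E$ thus has length zero. By Lemma 10, there is a line $L$ of any prescribed direction that misses $Z_0\cap E$ and has peaks of $U$ on both sides.

The component $Z_0$ is the intersection of its relatively open and closed neighbourhoods in $Z$. One of them, $Z_1$, misses $E\cap L$. An enclosure $G\subset G_0$ with $\overline G\cap Z=Z_1\subset G$ gives the cut.

**Step 2: the leading part of a cut.** An *ascending ray* is a lift under $w$ of a horizontal half-line directed to the right. A *descending ray* is a lift of one directed to the left. By (ii), a ray continues until it meets a critical point.

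At a critical point $q$, write $w=w(q)+\zeta^k$ in a local coordinate $\zeta$. There are ascending rays $R_j$, on which $\arg\zeta=2\pi j/k$, and descending rays $R_{j-1/2}$ between them. By the choice of $\theta$, these rays meet no other critical point.

If $q\in G$ and $h(q)>t_0$, then $R_j$ stays in $G$ and leaves every compact subset of $X$. Since $E$ is totally disconnected, it converges to a point $e_{q,j}\in E\cap G$.

Modify $\phi$ on $G\cap\{t_0<h<t_1\}$: give each point the value of $\phi$ at the place where its ascending ray reaches level $t_1$. Call the new function $\phi^*$. Only rays meeting $L$ can cause a change. By (ii), they lie in a compact subset of $X$ between these levels, so only finitely many critical points are involved. Therefore $\phi^*$ is, almost everywhere, the indicator of a set bounded by a compact piecewise smooth cycle $\gamma^*\subset X$.

Above level $t_0$, the function $\phi^*$ is locally constant off the descending rays from those critical points. Near such a point $q$, it equals $\phi(e_{q,j})$ in the sector containing $R_j$. So the part of $\gamma^*$ above level $t_0$ consists of the rays $R_{j-1/2}$, oriented away from $q$, with coefficients
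$$n_{q,j}=\phi(e_{q,j})-\phi(e_{q,j-1}).$$
Some coefficient is nonzero, because $U$ is connected and contains high points on both sides of $L$.

Among the critical values that carry a nonzero coefficient, let $c$ be the one with largest real part. From now on, sum only over $q$ with $w(q)=c$, and put
$$v=\sum n_{q,j}e_{q,j}.$$
The coefficients sum to zero. The positive ones belong to points in $G^+$, and the negative ones to points on the other side of $L$. Hence
$$v\text{ has a nonzero component normal to }L.\tag{12}$$

Let $z_{q,j}(s)$ be the point of $R_{j-1/2}$ at which $w=c-s$, and set
$$Y(s)=\sum n_{q,j}z_{q,j}(s),\qquad W(s)=\sum n_{q,j}D(z_{q,j}(s)).$$
Near $s=0$ these are convergent series in a fractional power of $s$, and both vanish at $0$. For small $\epsilon>0$ and $\lambda\to+\infty$, integration by parts gives
$$\oint_{\gamma^*}e^{\lambda w}dz=\lambda e^{\lambda c}\Big(\int_0^\epsilon e^{-\lambda s}Y(s)\,ds+O(e^{-\lambda\epsilon})\Big).\tag{13}$$
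The same formula holds with $dD$ and $W$ in place of $dz$ and $Y$.

Continuation from $s$ to $e^{i\pi}s$ carries $R_{j-1/2}$ to $R_j$. It turns $Y$ and $W$ into functions $Y^+$ and $W^+$ that are analytic on $(0,\infty)$. Since $V$ is bounded on $G$, formula (1) gives
$$Y^+(s)\to v,\qquad W^+(s)/s\to e^{-i\theta}\ell(v)\qquad(s\to\infty).\tag{14}$$

**Step 3: comparing two cuts.** Take a first cut, with data $Y_1,W_1,v_1$. Take a second cut whose line is parallel to $v_1$. By (2), we have an identity of entire functions of $\lambda$:
$$\oint_{\gamma_1^*}e^{\lambda w}dz\oint_{\gamma_2^*}e^{\lambda w}dD=\oint_{\gamma_1^*}e^{\lambda w}dD\oint_{\gamma_2^*}e^{\lambda w}dz.$$
Write $(f*g)(s)=\int_0^sf(t)g(s-t)\,dt$. By (13),
$$\int_0^\epsilon e^{-\lambda s}(Y_1*W_2-W_1*Y_2)(s)\,ds=O(e^{-\lambda\epsilon}).$$
By Watson's lemma, every coefficient of the fractional power series $Y_1*W_2-W_1*Y_2$ vanishes. Replacing $s$ by $e^{i\pi}s$ gives
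$$Y_1^+*W_2^+=W_1^+*Y_2^+$$
for small $s>0$. Each factor is bounded and holomorphic in a thin sector around any interval $(0,s_0]$. So both sides are analytic on $(0,\infty)$, and the identity holds for all $s>0$.

Divide by $s^2$ and let $s\to\infty$. By (14), $v_1\ell(v_2)=\ell(v_1)v_2$, that is,
$$\beta(v_1\bar v_2-\bar v_1v_2)=0.$$
So $v_2$ is parallel to $v_1$. This contradicts (12) for the second cut. ∎

## 7. Proof of Theorem 4

By Proposition 6, it suffices to exclude a purely unrectifiable state. By Proposition 11 we may normalize it. Put $h=\operatorname{Im}\mathcal C$.

**Step 1: there is a horizontal cut.** Fix $\delta,r_0>0$. Suppose that
$$\sup_{E\cap B(\xi,r)}|y-y(\xi)|\ge\delta r\qquad\text{for all }r<r_0$$
holds on a set of points $\xi$ of positive measure. A tangent at a density point of this set satisfies the same inequality at every point of its support and every scale. So do all its limits. But one of these limits is a horizontal line, by Proposition 11, which is a contradiction.

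Hence, at a.e. $\xi$, the inequality fails for arbitrarily small $r$. By the $5r$-covering lemma, the image under $y$ of any bounded part of $E$ has length $O(\delta)$. Thus $\mathcal H^1(y(E))=0$.

Lemmas 7(b) and 10 now give a horizontal cut. Translate so that $L=\mathbb R$ and $G^+=G\cap\{y>0\}$.

**Step 2: a difference equation.** Let $g=T+\kappa y\,\mathcal C'$, which is holomorphic on $X$. Put
$$\sigma_\pm=\frac{g\mp i\pi}{\mathcal C'},\qquad\Phi_\pm(w)=\frac1{2\pi i}\oint_\gamma\frac{g\mp i\pi}{\mathcal C-w}\,dz.$$
Integrate (3) over $\gamma$, and integrate the $dy$ term by parts. This gives
$$\oint_\gamma\Psi'(\mathcal C+i\pi)(g-i\pi)\,dz=\oint_\gamma\Psi'(\mathcal C-i\pi)(g+i\pi)\,dz.$$
For large $|w|$, we can let $\Psi'(\zeta)$ approximate $1/(\zeta-i\pi-w)$. By analytic continuation we obtain
$$\Phi_+(w)=\Phi_-(w+2\pi i)\qquad(\operatorname{Im}w>t_1).\tag{15}$$

Let $p$ be a liftable path with both endpoints in $\{\operatorname{Im}w>t_1\}$, and let $\tilde p_\iota$ be its lifts. Only finitely many lifts meet $\gamma$. Indeed, $\{(t,z)\in[0,1]\times\gamma:\mathcal C(z)=p(t)\}$ is compact, and nearby points of this set belong to the same lift.

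Near $p(t)$, let $z_\iota(w)$ be the branch of $\mathcal C^{-1}$ through $\tilde p_\iota(t)$. By the residue theorem, the function
$$\Phi_\pm(w)-\sum_\iota\big[\phi(z_\iota(w))-\phi(\tilde p_\iota(0))\big]\sigma_\pm(z_\iota(w)),$$
summed over the lifts that meet $\gamma$, extends holomorphically across $\mathcal C(\gamma)$ near $p(t)$. These germs continue $\Phi_\pm$ analytically along $p$. The terminal germ is
$$\Phi_\pm(w)-\sum_\iota n_\iota\sigma_\pm(z_\iota(w)),\qquad n_\iota=\phi(\tilde p_\iota(1))-\phi(\tilde p_\iota(0)).\tag{16}$$

**Step 3: a relation between branches.** Let $m$ be the supremum of the levels $t$ such that two high points on opposite sides of $L$ can be joined in $G\cap\{h>t\}$. Then $t_0<m\le t_1$.

Choose such a joining path that avoids critical points and on which $h>\max(t_0,m-2\pi)$. By Lemma 9, we can approximate its image by a path $p$ such that both $p$ and $p+2\pi i$ are liftable. If the approximation is close enough, some lift of $p$ still joins high points on opposite sides of $L$. So not all $n_\iota$ vanish for $p$.

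No lift of either path meets $\partial G$. The lifts of $p+2\pi i$ lie strictly above level $m$. By the definition of $m$, all the coefficients in (16) vanish for $p+2\pi i$. Continuing (15) along $p$ therefore gives
$$\sum_\iota n_\iota\sigma_+(z_\iota(w))=0\quad\text{near }p(1).\tag{17}$$
The branches in this finite, nontrivial sum take values at high points. Those with $n_\iota=1$ lie above $\mathbb R$, and those with $n_\iota=-1$ lie below it.

**Step 4: the contradiction.** By (1), $g\,dz=d(\kappa y\,\mathcal C+V)+\mathcal C\,dz$. Since $\mu$ is real, $\operatorname{Re}(\mathcal C\,dz)$ is closed on all of $\mathbb C$. Hence
$$\operatorname{Re}\big((g-i\pi)\,dz\big)=d\big(y\operatorname{Re}(\kappa\mathcal C)+f\big)$$
on $X$, for some $f$ that is continuous on $\mathbb C$. Thus (17) implies that
$$\operatorname{Re}(\kappa w)\sum_\iota n_\iota\,y(z_\iota(w))+\sum_\iota n_\iota f(z_\iota(w))\tag{18}$$
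is constant near $p(1)$. It remains constant when the branches are continued together.

Continue them along liftable paths in $\{\operatorname{Im}w>t_1\}$ that start near $p(1)$. They stay in $G$, stay high, and do not cross $\mathbb R$. So the first sum in (18) is bounded below by a positive constant, and the second sum is bounded. By Lemma 9, $|\operatorname{Re}(\kappa w)|$ can be made arbitrarily large at the endpoint. This contradicts the constancy of (18), and proves Theorems 4 and 1. ∎

## 8. Proofs of the corollaries

**Corollary 2.** One direction is in (R3). For the other, let $\xi\in E$ and $r\le\operatorname{diam}E$. Put
$$Q_0=E\cap B(\xi,r),\qquad Q_{k+1}=\{z\in E:\operatorname{dist}(z,Q_k)\le2^{-k}r\},\qquad Q=\overline{\textstyle\bigcup_k Q_k}.$$
Then $Q\subset B(\xi,3r)$, and $\mu|_Q$ is regular with a constant depending only on $A$. Apply Theorem 1 to $\mu|_Q$. With the boundedness of $T$ and (R1), it gives $c^2(\mu|_Q)\lesssim r$. Now apply (R3). ∎

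**Corollary 3.** We adapt Pajot's covering argument, as used in [NTV2]. For positive integers $p,q$, define the compact sets
$$F=\{\xi:\mu(B(\xi,r))\ge r/p\ \text{ for }0<r\le1\},$$
$$Z=\{\xi\in F:\mu(F\cap B(\xi,r))\ge r/q\ \text{ for }0<r\le1\}.$$
By the density theorem, the sets $Z$ cover $\mu$-almost all of $\mathbb C$ as $p$ and $q$ vary. Fix a nonempty $Z$. Constants may now depend on all these data.

By the $5r$-covering lemma, there are disjoint discs $B_i=B(\xi_i,r_i)$, with $\xi_i\in F\setminus Z$ and
$$r_i=\frac{\operatorname{dist}(\xi_i,Z)}{100(1+\operatorname{diam}F)},$$
such that the discs $5B_i$ cover $F\setminus Z$. Let $I_i$ be a diameter of $\frac12B_i$, and put
$$\sigma=\mu|_Z+\sum_i\mathcal H^1|_{I_i},\qquad\nu=\mu|_Z+\sum_i\frac{r_i}{\mu(\frac12B_i)}\,\mu|_{\frac12B_i}\le C\mu.$$

The measure $\sigma$ is compactly supported and regular. The upper bound follows from disjointness and $r_i\lesssim\mu(B_i)$. For $\xi\in Z$ and $r\le1$, the covering property gives $r/q\le\mu(F\cap B(\xi,r))\lesssim\sigma(B(\xi,2r))$. At a point of $I_i$, the lower bound comes from $I_i$ when $r\lesssim r_i$, and from a nearest point of $Z$ otherwise.

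Let $z\in I_i$ and $z'\in\frac12B_i$. Truncate $K$ smoothly at scale $\max(\varepsilon,r_i)$, and use the fact that $\sigma$ and $\nu$ have equal mass on each $\frac12B_j$. This gives
$$|T_\varepsilon\sigma(z)|\lesssim|T_\varepsilon(\mathcal H^1|_{I_i})(z)|+T_*\nu(z')+1+\Theta(z'),\qquad\Theta(z')=\sum_j\frac{r_j^2}{(r_j+|z'-\xi_j|)^2}.$$
For $z=z'\in Z$, the same bound holds without the first term.

The first term has squared $L^2(I_i)$ norm $O(r_i)$, by the boundedness of the Hilbert transform. By (R6), $T_*\nu\in L^2(\mu)$. Finally, the operator $\mathcal Mf(z)=\sup_rr^{-1}\int_{B(z,r)}|f|\,d\mu$ is bounded on $L^2(\mu)$, and
$$\int\Theta|f|\,d\mu\lesssim\sum_jr_j\inf_{B_j}\mathcal Mf\lesssim\int\mathcal Mf\,d\mu.$$
So $\Theta\in L^2(\mu)$.

Averaging over $z'$ and summing over $i$, we obtain $\sup_\varepsilon\|T_\varepsilon\sigma\|_{L^2(\sigma)}<\infty$. Theorem 1 and (R1) give $c^2(\sigma)<\infty$. By (R4), the support of $\sigma$ is rectifiable, and it contains $Z$. ∎
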